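\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{bem}[thm]{Remark}
\newtheorem{questions}[thm]{Questions}
\numberwithin{equation}{section}

\title{Rotation Segments of Smooth Torus Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Franks and Misiurewicz conjectured that a segment of irrational slope can be the rotation set of a torus homeomorphism only if one of its endpoints is rational. Avila has announced a smooth counterexample, which leaves the question of which segments occur for diffeomorphisms. We show that the answer depends on arithmetic, in the opposite way to what small divisor theory suggests. Every segment of a Diophantine line, and hence almost every segment in the plane, is the rotation set of a $C^\infty$ diffeomorphism. The examples preserve a linear foliation and the order along its leaves, just as quasiperiodically forced circle maps do. In contrast, the rotation segment of a Lipschitz map cannot be approximated too well by rational points. As a consequence, a Baire generic segment is not the rotation set of any diffeomorphism.
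\end{abstract}

\section{Introduction}

Any attempt to classify dynamical systems by their rotational behaviour begins by asking whether all orbits turn at the same average speed. For circle homeomorphisms they do, and Poincar\'e's theory rests on this. Herman \cite{Her83} showed that the same is true of quasiperiodically forced circle homeomorphisms $(\theta,x)\mapsto(\theta+\omega,T_\theta(x))$, which preserve the order on each vertical circle and permute these circles by an irrational rotation. J\"ager and Stark \cite{JS06} built their extension of Poincar\'e's classification on this fact.

For a general homeomorphism $f$ of $\T^2$ isotopic to the identity, with lift $F$, one has only the \emph{rotation set}
\[
 \rho(F)=\Big\{\lim_{i\to\infty}\frac{F^{n_i}(z_i)-z_i}{n_i}\ \Big|\ z_i\in\R^2,\ n_i\to\infty\Big\}.
\]
It is compact and convex \cite{MZ89}. If it has interior, then $f$ has infinitely many periodic orbits \cite{Fra89}. So for maps without periodic orbits, the rotation vector can fail to be unique only if $\rho(F)$ is a \emph{segment}, by which we always mean a compact segment of positive length. Franks and Misiurewicz \cite{FM90} conjectured that this never happens, and more precisely:
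\begin{itemize}
\item A rotation segment of rational slope contains a rational point.
\item A rotation segment of irrational slope has a rational endpoint.
\end{itemize}
The first statement, which we do not treat here, was proved for minimal maps and for maps with bounded deviations in \cite{Koc21,KPS21,PS20}. Concerning the second, Le Calvez and Tal \cite{LT18} excluded a rational point in the relative interior. However, in 2014 Avila announced a minimal $C^\infty$ diffeomorphism whose rotation set is a segment of irrational slope without rational points. This example is unpublished; see the accounts in \cite{BCJ,KPS21,LT18}.

One would like to know how exceptional it is. Exotic smooth quasiperiodic dynamics usually comes from Liouvillean frequencies, whereas Diophantine frequencies tend to enforce rigidity (e.g.\ \cite{FK18}). It is thus natural to hope that the conjecture survives for smooth maps under a Diophantine condition. Kwapisz \cite{Kwa02} proposed a priori bounds excluding certain segments for diffeomorphisms, but the proof has a gap, as explained in \cite{KPS21}. We know of no earlier result which, for diffeomorphisms, realises a prescribed segment of irrational slope without rational points, or excludes one on a line without rational points.

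Our aim is to prove the following two statements, which reverse the expected picture.
\begin{itemize}
\item Every segment contained in a Diophantine line is the rotation set of a $C^\infty$ diffeomorphism (Theorem~\ref{thm:dio}). So the conjecture fails in class $C^\infty$ for Lebesgue almost every segment.
\item The rotation segment of a Lipschitz homeomorphism satisfies an arithmetic condition of exponential type (Theorem~\ref{thm:liou}). So a Baire generic segment is not the rotation set of any $C^1$ diffeomorphism (Corollary~\ref{cor:generic}).
\end{itemize}
The examples are very close to the setting of Herman, J\"ager and Stark. They preserve a linear foliation, permute its leaves like a translation, and preserve the order on each leaf. The only difference is that the leaves are dense lines instead of circles. This already destroys the uniqueness of the rotation number, even for smooth maps with Diophantine data.

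The construction is by successive conjugations, as in \cite{AK70}. At Diophantine frequencies the usual source of convergence, a very good rational approximation, is missing. We replace it with a steering mechanism: a contraction, followed by a tiny push and the inverse of the contraction, amounts to a large push. This relation in the affine group is familiar from the study of distortion in diffeomorphism groups \cite{CF06,Avi08}. Hyperbolicity is also used to let small perturbations have large effects on cocycles in \cite{You97,WY13}. Here we use the relation to produce a single equation which lies extremely close to the conjugacy class of \emph{every} slowly varying equation with speeds in a given range. The next equation of the same kind is itself slowly varying, so the procedure can be iterated.

Section~\ref{sec:prelim} collects the preliminary facts and builds the steering mechanism. The Diophantine case is treated in Section~\ref{sec:dio}, and the Liouvillean case in Section~\ref{sec:liou}. The two arithmetic conditions are not complementary, and we end with some questions about what lies between them.

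\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|u\|_j$ for the largest supremum norm of the partial derivatives of $u$ of order at most $j$. For a diffeomorphism $h$ of $\R^d$ we put
\[
 |h|_j=2+\|h-\id\|_j+\|h^{-1}-\id\|_j .
\]
A \emph{family} is an increasing diffeomorphism of the real variable $x$ which depends smoothly on a parameter $\theta\in\R$, and possibly on the time $t$. We regard it as a diffeomorphism of $\R^2$ or $\R^3$ which preserves the parameters. Thus the norms always include derivatives in the parameters.

A function $V$ is identified with the vector field $V\partial_x$, and $\exp(V)$ is its time-one map. The \emph{generator} of a path $g_t$ is $(\partial_tg_t)\circ g_t^{-1}$. A family $h=h_{t,\theta}$ carries the solutions of $\dot x=a(t,x,\theta)$ to those of $\dot x=h_*a$, where
\[
 h_*a=(\partial_th+a\,\partial_xh)\circ h^{-1}.
\]

In Sections~\ref{sec:prelim} and~\ref{sec:dio}, $C_j$ denotes a number which depends only on $j$ and on the segment under consideration, and may change from line to line. We use the following consequences of the chain rule and Gronwall's inequality, for $j\ge1$ and $B\ge2$.
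\begin{itemize}
\item[(N1)] $|g\circ h|_j\le(|g|_j|h|_j)^{C_j}$ and $\|u\circ h\|_j\le|h|_j^{C_j}\|u\|_j$. A family with $\partial_xh\ge1/B$ and $\|h-\id\|_j\le B$ has $|h|_j\le B^{C_j}$.
\item[(N2)] Suppose $|\partial_xa|\le\ell$ and $\|a\|_j\le B$. Let $\Phi^{s,t}$ be the solution map of $\dot x=a$ from time $s$ to time $t$. For $|t-s|\le1$, its derivatives of orders $1,\dots,j$ in $(s,t,x,\theta)$ are at most $(Be^{\ell})^{C_j}$.
\item[(N3)] If $\sum_l\|u_l\|_{j+1}\le\varepsilon\le1/C_j$, then the composition $P$ of the finitely many families $\id+u_l$ satisfies $\|P-\id-\sum_lu_l\|_j\le C_j\varepsilon^2$.
\end{itemize}
The last one follows by induction on the number of factors from the inequality $\|u\circ(\id+w)-u\|_j\le C_j\|u\|_{j+1}\|w\|_j$, valid for $\|w\|_j\le1$.

\subsection{Rotation Sets and Diophantine Lines}

The rotation set is unchanged under conjugation by a homeomorphism commuting with $\Z^2$, and $\rho(F^q-p)=q\rho(F)-p$ for $q\ge1$, $p\in\Z^2$. We need two further results.

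\begin{thm}[Misiurewicz and Ziemian \cite{MZ89}]\label{thm:MZ}
The set $\rho(F)$ is compact and convex. It contains the vector $\int(F-\id)\,d\mu$ for every $f$-invariant probability measure $\mu$, and each extreme point is of this form with $\mu$ ergodic. If $F_k\to F$ uniformly, $\rho_k\in\rho(F_k)$ and $\rho_k\to\rho$, then $\rho\in\rho(F)$.
\end{thm}

\begin{thm}[Franks \cite{Fra89}]\label{thm:franks}
If $0$ lies in the interior of $\rho(F)$, then $F$ has a fixed point.
\end{thm}

\begin{definition}[Diophantine Lines]
The line $\{u\in\R^2\mid\xi_0+\xi_1u_1+\xi_2u_2=0\}$ is called Diophantine if there are $\gamma>0$ and an integer $\sigma\ge1$ such that $|\xi\cdot v|\ge\gamma|v|^{-\sigma}$ for all $v\in\Z^3\setminus\{0\}$.
\end{definition}

Such a line has irrational slope and contains no rational point. We parametrise segments by their endpoints. Then almost every segment lies on a Diophantine line.

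Fix a segment $I=\{\rho_0+s\nu\mid|s|\le1\}$ on a Diophantine line. We introduce linear coordinates $(t,y,\theta)$ on $\R\times\R^2$ by
\[
 (t,u)=(t,\ t\rho_0+y\nu+\theta\nu^\perp),
\]
and write $\Lambda$ for the lattice $\Z^3$ in these coordinates. The linear form $\theta$ is a multiple of $\xi$. Let $\cP$ be the space of smooth $\Lambda$-periodic functions. For $\tau\in\cP$ consider the equation
\begin{equation}\label{eq:ode}
 \dot y=\tau(t,y,\theta),
\end{equation}
in which $\theta$ is a parameter. In the original coordinates it reads $\dot u=\rho_0+\tau\nu$, with a $\Z^3$-periodic right-hand side. Its time-one map $F_\tau$ is therefore the lift of a $C^\infty$ diffeomorphism of $\T^2$ isotopic to the identity. Clearly
\begin{equation}\label{eq:trivial}
 \rho(F_\tau)\subseteq\{\rho_0+s\nu\mid|s|\le\|\tau\|_0\},
\end{equation}
and a constant $\tau=s$ gives the translation by $\rho_0+s\nu$.

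Let $\cG$ be the group of families $h(t,y,\theta)=(t,h_{t,\theta}(y),\theta)$ which commute with $\Lambda$. For $h\in\cG$, the restriction of $h$ to $\{t=0\}$ conjugates $F_\tau$ to $F_{h_*\tau}$. Hence these two maps have the same rotation set. The map $h_*$ is affine, with linear part $h^\sharp E=(E\,\partial_yh)\circ h^{-1}$. We have
\begin{equation}\label{eq:sharp}
 (g\circ h)^\sharp=g^\sharp h^\sharp,\qquad\|h^\sharp E\|_j\le|h|_{j+1}^{C_j}\|E\|_j .
\end{equation}

The Diophantine condition enters only through the next lemma, a standard transference statement.

\begin{lem}\label{lem:forms}
There is $\kappa\ge1$ with the following property. For every linear form $\ell$ on $\R^3$ and every $\varepsilon\in(0,1/2)$, there are a linear form $\ell'$ with $\ell'(\Lambda)\subseteq2\Z$ and a number $K\in[0,\varepsilon^{-\kappa}]$ such that all coefficients of $\ell'-\ell-K\theta$ have modulus at most $\varepsilon$.
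\end{lem}

\begin{proof}
The forms which are even on $\Lambda$ make up a lattice in the dual space. The characters of the quotient torus are $\ell\mapsto e^{\pi i\ell(v)}$ with $v\in\Lambda$. On this torus take a smooth function $g\ge0$ of mean $1$, supported in the $\varepsilon$-neighbourhood of $0$, with $|\hat g(v)|\le C(\varepsilon|v|)^{-\sigma-4}$. The average of $g(\ell+K\theta)$ over $K\in[0,K_0]$ is at least
\[
 1-\frac{C}{K_0}\sum_{v\in\Lambda\setminus\{0\}}\frac{|\hat g(v)|}{|\theta(v)|}\ \ge\ 1-\frac{C'\varepsilon^{-\sigma-4}}{K_0}.
\]
This is positive for $K_0=\varepsilon^{-\kappa}$ if $\kappa$ is large.
\end{proof}

\subsection{Steering by Small Perturbations}

We now construct an equation on the line which can be made to perform any given diffeomorphism by means of an extremely small perturbation.

Fix an even smooth function $X:\R\to[0,1]$ which equals $1$ on $[-2,2]$, is positive on $(-3,3)$ and vanishes elsewhere. We require that $X=v^2e^{-1/v}$ for small $v=3-|x|>0$. For a smooth function $\varphi$ with support in $(-2,2)$ and $|\varphi|\le1/2$, put
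\[
 X_\varphi=X+\varphi,\qquad s_\varphi(x)=\int_0^x\frac{du}{X_\varphi(u)} .
\]
Then $s_\varphi$ is a diffeomorphism from $(-3,3)$ onto $\R$. Near $\pm3$ we have $s_0X=\pm v^2+\mathrm{const}\cdot X$. So $s_0X$ extends to a smooth function $D$ with compact support in $(-4,4)$. Let $D_\varphi=s_\varphi X_\varphi$ on $(-3,3)$ and $D_\varphi=D$ elsewhere.

On $[2,3)$ and on $(-3,-2]$ the difference $s_\varphi-s_0$ is a constant $c_\pm$ with $|c_\pm|\le2$. On these intervals $D_\varphi=D+c_\pm X$, and $\psi_\varphi=s_0^{-1}\circ s_\varphi$ equals $\exp(c_\pm X)$. It follows that $D_\varphi$ is smooth, and that $\psi_\varphi$ extends by the identity to a diffeomorphism of $\R$. This diffeomorphism conjugates $X_\varphi$ to $X$ and $D_\varphi$ to $D$, and
\begin{equation}\label{eq:psi}
 |\psi_\varphi|_j\le(2+\|\varphi\|_j)^{C_j}.
\end{equation}
In the coordinate $s_\varphi$, the flows of $X_\varphi$ and $D_\varphi$ are translations and dilations. Hence, for all $c\in\R$ and $\lambda>0$,
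\begin{equation}\label{eq:amplify}
 \exp(cX_\varphi)=\exp\big((\log\lambda)D_\varphi\big)\circ\exp\big(c\lambda^{-1}X_\varphi\big)\circ\exp\big(-(\log\lambda)D_\varphi\big).
\end{equation}
Outside $(-3,3)$ both sides are the identity.

The maps $\exp(cX_\varphi)$ can thus be produced by very small pushes. To combine them, put $U^c_\varphi=\exp(cX_\varphi)\circ\exp(-cX)$. This map is the identity outside the $|c|$-neighbourhood of $\supp\varphi$. By (\ref{eq:psi}) and Taylor's formula, for $|c|\le1$,
\begin{equation}\label{eq:taylor}
 U^c_\varphi(x)=x+c\varphi(x)+c^2Q_\varphi(c,x),\qquad\|Q_\varphi\|_j\le(2+\|\varphi\|_{j+2})^{C_j}.
\end{equation}
Given a smooth cut-off $\chi:\R\to[0,1]$ with support in $(-2,2)$, we define
\[
 \varphi_n=\tfrac12\chi(x)\cos(\pi nx/2)\quad(n\ge0),\qquad\varphi_n=\tfrac12\chi(x)\sin(\pi nx/2)\quad(n<0).
\]
A smooth function $V(x,\theta)$ supported in $\{\chi=1\}$ has an expansion $V=\sum_nc_n(\theta)\varphi_n(x)$, obtained by multiplying its Fourier series of period $4$ by $\chi$.

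\begin{lem}\label{lem:round}
For every $j\ge1$ there is $j'>j$ such that, for every $\chi$, the following holds with a constant $C=C(j,\chi)$. Let $R=\id+V$ be a family with $V$ supported in $\{\chi=1\}$ and $\|V\|_{j'}\le\varepsilon\le1/C$. Let $N\ge1$, and let $P$ be the composition of the families $U^{c_n}_{\varphi_n}$, $|n|\le N$, in the order of the indices. Then
\[
 \|R\circ P^{-1}-\id\|_j\le C\varepsilon(\varepsilon+1/N).
\]
Moreover $\|c_n\|_j\le C\varepsilon$, and every partial composition $P'$ satisfies $\|P'-\id\|_j\le C\varepsilon$.
\end{lem}

\begin{proof}
Integration by parts gives $\|c_n\|_{j+1}\le C\varepsilon(1+|n|)^{j+1-j'}$. The norms $\|\varphi_n\|_{j+1}$ and $\|Q_{\varphi_n}\|_{j+1}$ are at most $C(1+|n|)^{C_j}$. For $j'$ large in terms of $j$ we therefore have
\[
 \sum_n\|c_n\varphi_n\|_{j+1}\le C\varepsilon,\qquad\sum_{|n|>N}\|c_n\varphi_n\|_j\le\frac{C\varepsilon}{N},\qquad\sum_n\|c_n^2Q_{\varphi_n}(c_n,\cdot)\|_{j+1}\le C\varepsilon^2.
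\]
By (\ref{eq:taylor}) and (N3), this gives the bound for $P'$ and $\|P-R\|_j\le C\varepsilon(\varepsilon+1/N)$. Since $R\circ P^{-1}-\id=(R-P)\circ P^{-1}$, the claim follows from (N1).
\end{proof}

\begin{lem}[Steering Lemma]\label{lem:steer}
For every integer $m\ge1$ there are integers $M\ge m$ and $w$ such that the following holds for all $B\ge2$ and all integers $N\ge B^w$. There is a smooth function $d(t,x)$, supported in a compact set $\Omega\subset(0,1)\times(-4,4)$, with
\[
 \|d\|_j\le N^{4j+4}\qquad(0\le j\le M)
\]
and with the following property. Let $S=(S_\theta)$ be a family which is the identity outside $[-1,1]$ and has $|S|_M\le B$. Then there is a smooth function $r(t,x,\theta)$, supported in $\Omega\times\R$, such that the solution map $W_t$ of $\dot x=d+r$ from time $0$ to time $t$ satisfies
\[
 W_1=S,\qquad\|r\|_m\le N^{-6m},\qquad|W|_j\le N^{C_jm}\quad(1\le j\le m).
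\]
The function $r(\cdot,\cdot,\theta)$ is determined by $S_\theta$ alone, by a rule which does not depend on $\theta$.
\end{lem}

\begin{proof}
In this proof $C$ denotes constants which depend only on $m$. By taking $w$ large, we may assume that any $B^C$ is smaller than any prescribed positive power of $N$. Put $\lambda=N^{14m}$ and $k_0=56m$.

Choose integers $M=j_0>j_1>\dots>j_{k_0}=m$ with $j_{k-1}\ge j_k'$, in the notation of Lemma~\ref{lem:round}. Choose cut-offs $\chi_1,\dots,\chi_{k_0}$, supported in $(-2,2)$, such that $\chi_1=1$ on $[-1,1]$ and $\chi_{k+1}=1$ on a neighbourhood of $\supp\chi_k$.

\medskip\noindent\textbf{Step 1: Factorisation.} Let $S^{(l)}=\id+\frac lN(S-\id)$ for $0\le l\le N$. By (N1), $|S^{(l)}|_M\le B^C$. The family $S$ is the composition of the $N$ pieces
\[
 R_0=S^{(l)}\circ(S^{(l-1)})^{-1}=\id+\tfrac1N(S-\id)\circ(S^{(l-1)})^{-1}.
\]
Each piece is supported in $[-1,1]$ and satisfies $\|R_0-\id\|_M\le N^{-1/2}$.

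For each piece and $k=1,\dots,k_0$, apply Lemma~\ref{lem:round} to $R_{k-1}$, with $j=j_k$ and $\chi=\chi_k$. This gives a product $P_k$ and a remainder $R_k=R_{k-1}\circ P_k^{-1}$. The remainder is supported within $CN^{-1/2}$ of $\supp\chi_k$, so the lemma can be applied again. By induction,
\[
 \|R_k-\id\|_{j_k}\le N^{-1/2-k/4}.
\]
Consequently
\begin{equation}\label{eq:factor}
 R_0=R_{k_0}\circ P_{k_0}\circ\dots\circ P_1,\qquad\|R_{k_0}-\id\|_m\le\lambda^{-1}.
\end{equation}
Each $P_k$ consists of $2(2N+1)$ factors $\exp(cX_\varphi)$, counting those with $\varphi=0$. Here $c=c(\theta)$ satisfies $\|c\|_m\le1$. The list of the functions $\varphi$ does not depend on $S$, and $\|X_\varphi\|_j+\|D_\varphi\|_j\le CN^j$ for $j\le M$.

\medskip\noindent\textbf{Step 2: Realisation in time.} Divide $[0,1]$ into $N^3$ equal slots. Fix a smooth function $\zeta:\R\to[0,1]$ which is $0$ on $(-\infty,1/4]$ and $1$ on $[3/4,\infty)$. In the slot $[i/N^3,(i+1)/N^3]$, the field $N^3\zeta'(N^3t-i)V$ produces the map $\exp(V)$.

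We go through the factors of all the pieces in the order in which they act. A factor $\exp(cX_\varphi)$ receives three consecutive slots, with
\[
 V=-(\log\lambda)D_\varphi,\qquad V=c\lambda^{-1}X_\varphi,\qquad V=(\log\lambda)D_\varphi .
\]
By (\ref{eq:amplify}) these produce the factor exactly. A remainder $R_{k_0}$ receives one slot, in which we use the generator of the path $\id+\zeta(N^3t-i)(R_{k_0}-\id)$. At most $CN^2\le N^3$ slots are needed, and in the others the field is zero.

Let $d$ be the sum of the fields involving $D_\varphi$, and $r$ the sum of all the others. Then $d$ does not depend on $S$, and $W_1=S$. Moreover
\[
 \|d\|_j\le C(\log\lambda)N^{3j+3}\le N^{4j+4},\qquad\|r\|_m\le CN^{3m+3}\lambda^{-1}\le N^{-6m}.
\]
All operations were carried out for each $\theta$ separately.

It remains to bound $W$. In any slot, $W_t$ is the composition of a number of maps which is bounded by an absolute constant. They are of two kinds.

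The factors already completed contribute $S^{(l-1)}$, some $P_k\circ\dots\circ P_1=R_k^{-1}\circ R_0$, a partial composition of $P_{k+1}$, and possibly one map $\exp(-cX)$. Each of these has $|\cdot|_m\le N$.

The current factor contributes either the path towards $R_{k_0}$, or at most three flow maps of $D_\varphi$ and $X_\varphi$ for times at most $\log\lambda$. The latter are conjugate by $\psi_\varphi$ to flow maps of the fixed fields $D$ and $X$. By (\ref{eq:psi}), (N1) and (N2), all these maps have $|\cdot|_j\le(N\lambda)^{C_j}$, time derivatives included. Now (N1) gives $|W|_j\le N^{C_jm}$.
\end{proof}

Any larger $M$ also works, after increasing $w$. We shall therefore assume, here and below, that $M$ and $w$ are non-decreasing functions of $m$.

\subsection{A Periodic Equation Close to Many Conjugacy Classes}

The Steering Lemma on its own is wasteful, since $d$ is much larger than the displacement it achieves. We need to lose almost nothing in speed. To this end we squeeze long intervals into very short ones and do the steering there.

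\begin{prop}\label{prop:model}
For every $m\ge1$ there are $M$ and $w$ such that the following holds for all $\eta\in(0,1/100]$ and all integers $N\ge e^{w/\eta}$. There is a smooth function $b(t,x)$, of period $2$ in both variables, with
\[
 |b|\le1+3\eta,\qquad\|b\|_j\le N^{11j}\quad(1\le j\le M)
\]
and with the following property. For every smooth $a(t,x,\theta)$ with $|a|\le1-\eta$ and $\|a\|_M\le1$, there is a family $h=h_{t,\theta}$ such that
\[
 \|h_*a-b\|_m\le N^{-m},\qquad\|h-\id\|_0\le10,\qquad|h|_j\le N^{C_jm}\quad(1\le j\le m).
\]
The map $h$ commutes with every translation in $2\Z\times2\Z\times\R$ which leaves $a$ invariant.
\end{prop}

\begin{proof}
Take $M$ from Lemma~\ref{lem:steer}. Again $C$ depends only on $m$, and by the choice of $w$ we may assume $e^{C/\eta}\le N$ for each such constant. For $n\in\Z$, the \emph{cells} of time $n$ are the intervals
\[
 [i-1+\eta/4,\ i+1-\eta/4],\qquad i\in n+2\Z .
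\]

\medskip\noindent\textbf{Step 1: Reduction to maps supported in cells.} Let $\Phi^{s,t}$ be the solution map of $\dot x=a$. Take a $2$-periodic function $\chi:\R\to[0,1]$ with $\|\chi\|_j\le C_j\eta^{-j}$ which equals $1$ on $[-1+\eta/2,1-\eta/2]$ and vanishes within $\eta/4$ of the odd integers. Let $k_n^+$ be the solution map of $\dot x=\chi(x-n)a$ from time $n$ to time $n+1$, and put
\[
 k_n^-=k_{n-1}^+\circ\Phi^{n,n-1},\qquad S_n=k_n^+\circ(k_n^-)^{-1}.
\]
Suppose $x$ lies within $\eta/4$ of an integer $i\in n+1+2\Z$. Then $k_n^+(x)=x$. Since $|a|\le1-\eta$, the solution of $\dot x=a$ through $(n,x)$ stays within $1-3\eta/4$ of $i$ during $[n-1,n]$. There the cut-off $\chi(\cdot-n+1)$ equals $1$, so $k_n^-(x)=x$ as well. Thus $S_n$ is the identity outside the cells of time $n$, and preserves each cell.

By (N2) we have $|k_n^\pm|_M,\,|S_n|_M\le B$, with $B=e^{C/\eta}$. For $i\in n+2\Z$ let $S_{n,i}(x)=S_n(i+x)-i$ for $|x|\le1$, extended by the identity. Lemma~\ref{lem:steer} applies to these families. It gives one function $d$ and perturbations $r_{n,i}$.

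\medskip\noindent\textbf{Step 2: Squeezing and steering.} Put $\delta=N^{-5}$. Let $\varsigma$ be a smooth non-decreasing function with $\varsigma(x+2)=\varsigma(x)+2$ and $\varsigma(1)=1$, which vanishes on $[-1+\eta/4,1-\eta/4]$ and has $j$-th derivative at most $C_j\eta^{-j}$. Define
\[
 A_n(x)=n+\delta(x-n)+(1-\delta)\varsigma(x-n).
\]
Then $A_n'\ge\delta$, and $A_n(x)=i+\delta(x-i)$ on the cell of time $n$ with centre $i$. Each $A_n$ fixes all integers, so $|A_{n+1}-A_n|\le1$.

During $[n,n+\eta]$ we use the field
\begin{equation}\label{eq:window}
 \sum_{i\in n+2\Z}\frac\delta\eta\,(d+r_{n,i})\Big(\frac{t-n}\eta,\frac{x-i}\delta,\theta\Big),
\end{equation}
whose terms have disjoint supports. Let $W_t$ be its solution map starting at time $n$. On the squeezed cell with centre $i$, the map $W_{n+\eta}$ is a rescaled copy of $S_{n,i}$. Outside the squeezed cells it is the identity. Therefore $W_{n+\eta}\circ A_n=A_n\circ S_n$.

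Choose a smooth $s:[0,1]\to[0,1]$ which is $0$ near $[0,\eta]$ and $1$ near $1$, with $0\le s'\le1+3\eta$ and $\|s\|_j\le C_j\eta^{-j}$. Put
\[
 G_t=\begin{cases}W_t\circ A_n,&t\in[n,n+\eta],\\[2pt]
 \big((1-s(t-n))A_n+s(t-n)A_{n+1}\big)\circ S_n,&t\in[n+\eta,n+1].\end{cases}
\]
This is a smooth path from $A_n$ to $A_{n+1}\circ S_n$ which is constant near both ends. Finally let
\[
 h_t=G_t\circ k_n^-\circ\Phi^{t,n}\qquad(t\in[n,n+1]).
\]
For $t$ slightly below $n+1$ this equals $A_{n+1}\circ k_n^+\circ\Phi^{t,n}=A_{n+1}\circ k_{n+1}^-\circ\Phi^{t,n+1}$. That is also its value slightly above $n+1$. So $h$ is smooth.

\medskip\noindent\textbf{Step 3: Estimates.} The quantity $\Phi^{t,n}(x(t))$ is constant along solutions of $\dot x=a$. Hence $h_*a$ is the generator of $G_t$.

On $[n,n+\eta]$ this generator is (\ref{eq:window}). We let $b$ be the part coming from $d$. As $\delta\le\eta$ and $\eta^{-1}\le N$, it satisfies $|b|\le1$ and $\|b\|_j\le N^{9j}$. The remaining part has $C^m$-norm at most $\delta^{-m}N^{-6m}=N^{-m}$.

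On $[n+\eta,n+1]$ the generator is
\[
 b=s'\cdot(A_{n+1}-A_n)\circ\big((1-s)A_n+sA_{n+1}\big)^{-1},
\]
which does not depend on $a$. We have $|b|\le1+3\eta$. The map being inverted has $x$-derivative at least $\delta$. So the derivatives of $b$ of order $j\ge1$ are at most $C\eta^{-C}\delta^{-2j}\le N^{11j}$.

The function $b$ has period $2$ in both variables. The maps $G_t$, $k_n^-$ and $\Phi^{t,n}$ move points by at most $3$, $2$ and $1$ respectively. The bound on $|h|_j$ follows from (N1) and Lemma~\ref{lem:steer}. Every step is carried out for each $\theta$ separately and is compatible with even translations in $t$ and $x$. This gives the last assertion.
\end{proof}

\section{The Diophantine Case}\label{sec:dio}

\begin{thm}\label{thm:dio}
Let $I$ be a segment contained in a Diophantine line. Then there is a $C^\infty$ diffeomorphism $f$ of $\T^2$, isotopic to the identity, with a lift $F$ such that
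\[
 \rho(F)=I .
\]
Furthermore:
\begin{itemize}
\item[(a)] $F$ permutes the lines parallel to $I$ in the same way as a translation by a vector of $I$, and preserves the order on them.
\item[(b)] For every $\rho\in I$, the map $f$ is a $C^\infty$-limit of smooth conjugates of the translation by $\rho$.
\end{itemize}
\end{thm}

We first transplant Proposition~\ref{prop:model} to the torus, at a very large scale along the leaves $\{\theta=\mathrm{const}\}$. The price is a rapid, but only polynomial, oscillation across the leaves. Let us call $\tau\in\cP$ \emph{$(L,K,M)$-slow} if
\[
 |\partial_t^{\alpha_1}\partial_y^{\alpha_2}\partial_\theta^{\alpha_3}\tau|\le L^{-\alpha_1-\alpha_2}K^{\alpha_3}\qquad\text{whenever }1\le\alpha_1+\alpha_2+\alpha_3\le M .
\]

\begin{lem}\label{lem:step}
There is a constant $\kappa_1\ge1$, and for every $m\ge1$ there are $M=M(m)$ and $w=w(m)$, such that the following holds. Let $\beta\in[1,3/2]$, $\eta\in(0,1/100]$, and let $N\ge e^{w/\eta}$ be an integer. Then there is an $(N^{13},N^{\kappa_1},M)$-slow function $\tau^*\in\cP$ with $|\tau^*|\le\beta+10\eta$ and with the following property. If $K\ge N$, and $\tau\in\cP$ is $(N^{26},K,M)$-slow with $|\tau|\le\beta$, then there is $h\in\cG$ such that
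\[
 \|h_*\tau-\tau^*\|_j\le K^{C_j}N^{-m},\qquad|h|_j\le(KN^m)^{C_j}\qquad(1\le j\le m).
\]
\end{lem}

\begin{proof}
Put $L=N^{25}$ and $c=\beta/(1-2\eta)$. Apply Lemma~\ref{lem:forms}, with $\varepsilon=L^{-3}$, to the forms $t/L$ and $y/(cL)$. We obtain forms
\[
 \bar t=\frac{t+\varepsilon_1t+\varepsilon_2y}{L}+K_1\theta,\qquad\bar x=\frac{y/c+\varepsilon_3t+\varepsilon_4y}{L}+K_2\theta,
\]
which take even values on $\Lambda$ and have $|\varepsilon_i|\le L^{-2}$ and $|K_i|\le2L^{3\kappa}$. In a leaf, a curve of slope $dy/dt=s$ has slope
\[
 \frac{d\bar x}{d\bar t}=\Pi(s)=\frac{s/c+\varepsilon_3+\varepsilon_4s}{1+\varepsilon_1+\varepsilon_2s}.
\]
On $[-3,3]$, the map $\Pi$ differs from $s/c$ by $O(L^{-2})$ in every $C^j$-norm.

Let $b$ be given by Proposition~\ref{prop:model}, and put $\tau^*=\Pi^{-1}(b(\bar t,\bar x))$. This function is $\Lambda$-periodic, and
\[
 |\tau^*|\le c(1+3\eta)+O(L^{-2})\le\beta+10\eta .
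\]
Up to constants depending on $m$, each derivative in $t$ or $y$ costs a factor $N^{11}/L=N^{-14}$, and each derivative in $\theta$ costs $N^{11}L^{3\kappa}$. So $\tau^*$ is $(N^{13},N^{\kappa_1},M)$-slow with $\kappa_1=75\kappa+12$, once $w$ is large.

Now let $K$ and $\tau$ be given, and put $\bar\theta=KL^{3\kappa+2}\theta$. The linear change from $(t,y,\theta)$ to $(\bar t,\bar x,\bar\theta)$ and its inverse have norm at most $K^{C_1}$. The fields $\partial_{\bar t}$ and $\partial_{\bar x}$ are combinations of $\partial_t$ and $\partial_y$ with coefficients $O(L)$. Also
\[
 \partial_{\bar\theta}=K^{-1}L^{-3\kappa-2}\big(\partial_\theta+O(L^{3\kappa+1})\partial_t+O(L^{3\kappa+1})\partial_y\big).
\]
As $N^{26}=NL$, all derivatives of $\tau$ of orders $1,\dots,M$ in the new coordinates are $O(1/N)$. Hence $a=\Pi(\tau)$ satisfies $|a|\le1-\eta$ and $\|a\|_M\le1$ in these coordinates.

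Proposition~\ref{prop:model} gives a diffeomorphism $g$ which preserves $\bar t$ and $\theta$ and commutes with $\Lambda$. It maps the solution curves of $\dot y=\tau$ onto those of $\dot y=\tau'$, where $\tau'=\Pi^{-1}(g_*a)\in\cP$. Writing $r=g_*a-b$, we have
\[
 \tau'-\tau^*=r\int_0^1(\Pi^{-1})'(b+sr)\,ds .
\]
In the original coordinates we thus get, for $1\le j\le m$,
\[
 \|\tau'-\tau^*\|_j\le K^{C_j}N^{-m},\qquad\|\tau'\|_j\le K^{C_j},\qquad|g|_j\le(KN^m)^{C_j}.
\]
Moreover $|\partial_y\tau'|=O(N^{11}/L)$, which is at most $1$.

The map $g$ need not preserve $t$, so we correct it. It changes $\bar x$ by at most $10$ and fixes $\bar t$ and $\theta$. So it changes $y$ by $O(L)$, and $t$ by $O(|\varepsilon_2|L)$, which is at most $1$. Let $h(z)$ be the point on the $\tau'$-solution curve through $g(z)$ which has the same $t$-coordinate as $z$. The inverse of $h$ is obtained in the same way from $g^{-1}$ and $\tau$. Then $h\in\cG$ and $h_*\tau=\tau'$. Since $|\partial_y\tau|,|\partial_y\tau'|\le1$, the bound on $|h|_j$ follows from (N1) and (N2).
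\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dio}]
\textbf{Step 1: Choice of parameters.} For $k\ge1$ let
\[
 \beta_k=1+\frac1k,\qquad\eta_k=\frac1{100\,k(k+1)} .
\]
Since $2^k\eta_k\to\infty$, we can choose an integer $N_1\ge2$ and a non-decreasing unbounded sequence of integers $p_k\ge2$ such that
\[
 2^{k-1}\log N_1\ge w(p_k^2)/\eta_k\qquad\text{for all }k .
\]
Put $m_k=p_k^2$ and $N_{k+1}=N_k^{p_k}$. Then $N_k\ge e^{w(m_k)/\eta_k}$.

Let $\tau_k$ be the function $\tau^*$ of Lemma~\ref{lem:step} for the parameters $m_k,\beta_{k+1},\eta_k,N_k$. Then $|\tau_k|\le\beta_k$. Since $N_{k+1}^{13}\ge N_k^{26}$ and $M(m_{k+1})\ge M(m_k)$, the function $\tau_{k+1}$ is $(N_k^{26},K_k,M(m_k))$-slow with $K_k=N_{k+1}^{\kappa_1}$. So the lemma applies to $\tau_{k+1}$ at level $k$. It gives $h_k\in\cG$ with
\[
 (h_k)_*\tau_{k+1}=\tau_k+E_k .
\]
We have $K_k=N_k^{\kappa_1p_k}$ and $N_k^{m_k}=N_{k+1}^{p_k}$. Therefore, for $1\le j\le m_k$,
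\begin{equation}\label{eq:Ek}
 \|E_k\|_j\le N_k^{C_jp_k-p_k^2},\qquad|h_k|_j\le N_{k+1}^{C_jp_k}.
\end{equation}

\medskip\noindent\textbf{Step 2: Convergence.} Write $H_{l,k}=h_l\circ\dots\circ h_{k-1}$ for $l<k$, and $H_{k,k}=\id$. Fix $j\ge1$. The bound (\ref{eq:Ek}) for $|h_i|_{j+1}$ holds for all but finitely many $i$. Also $N_1N_2\cdots N_k\le N_k^2$. By (\ref{eq:sharp}) there is thus a constant $A_j$ such that
\[
 \|H_{l,k}^\sharp E\|_j\le A_jN_k^{C_jp_k}\|E\|_j\qquad\text{for all }l\le k\text{ and }E\in\cP .
\]
As $p_k\to\infty$, the term $-p_k^2$ in (\ref{eq:Ek}) dominates. For all large $k$, depending on $j$, and all $l\le k$,
\begin{equation}\label{eq:summable}
 \|H_{l,k}^\sharp E_k\|_j\le2^{-k}.
\end{equation}
Now $(H_{l,k+1})_*\tau_{k+1}-(H_{l,k})_*\tau_k=H_{l,k}^\sharp E_k$. So the functions $(H_{1,k})_*\tau_k$ converge in $C^\infty$ to some $\tau_\infty\in\cP$, and for every $l$
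\begin{equation}\label{eq:tail}
 (H_{1,l}^{-1})_*\tau_\infty=\tau_l+\sum_{k\ge l}H_{l,k}^\sharp E_k .
\end{equation}
We put $F=F_{\tau_\infty}$. Property (a) holds for every map of the form $F_\tau$.

\medskip\noindent\textbf{Step 3: The rotation set.} For large $l$, the function (\ref{eq:tail}) has modulus at most $\beta_l+2^{1-l}$. Its time-one map is conjugate to $F$ and has the same rotation set. Letting $l\to\infty$ in (\ref{eq:trivial}) gives $\rho(F)\subseteq I$.

Conversely, let $s\in[-1,1]$. Lemma~\ref{lem:step} also applies at level $k$ to the constant function $s$. It gives $g_k\in\cG$ with $(g_k)_*s=\tau_k+E_k'$, where $E_k'$ obeys the bound (\ref{eq:Ek}) and hence (\ref{eq:summable}). Therefore
\[
 (H_{1,k}\circ g_k)_*s=(H_{1,k})_*\tau_k+H_{1,k}^\sharp E_k'\ \longrightarrow\ \tau_\infty\qquad\text{in }C^\infty .
\]
So $f$ is a $C^\infty$-limit of smooth conjugates of the translation by $\rho_0+s\nu$, which is (b). The corresponding lifts have rotation set $\{\rho_0+s\nu\}$. By Theorem~\ref{thm:MZ}, $\rho_0+s\nu\in\rho(F)$.
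\end{proof}

\begin{bem}
The endpoints of $I$ are realised by ergodic measures. So the equation $\dot y=\tau_\infty(t,y,\theta)$ has solutions of mean velocity $1$ for some values of $\theta$, and of mean velocity $-1$ for others. Its right-hand side is smooth and quasiperiodic in $(t,y)$, with Diophantine frequencies. Thus Herman's theorem on the existence of a rotation number does not extend from equations which are periodic in $y$ to those which are quasiperiodic in $y$.
\end{bem}

\section{The Liouvillean Case}\label{sec:liou}

We now show that some arithmetic condition is necessary in Theorem~\ref{thm:dio}. For a segment $I$, let $\ell$ be a linear form of norm $1$ on $\R^2$ which vanishes on the direction of $I$. For $R\ge1$ put
\[
 \Psi_I(R)=\min\{|\ell(v)|\mid v\in\Z^2,\ 0<|v|\le R\}.
\]
This function is non-increasing and at most $1$. It is positive if the slope of $I$ is irrational.

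\begin{thm}\label{thm:liou}
Let $f$ be a Lipschitz homeomorphism of $\T^2$ isotopic to the identity. Suppose that $\rho(F)=I$ is a segment without rational points, and let $I'$ be a compact subset of its relative interior. Then there is $C>0$ such that
\[
 \dist(p/q,I)\ \ge\ e^{-Cq}\,\Psi_I(e^{Cq})
\]
for all $p\in\Z^2$ and $q\ge1$ such that the orthogonal projection of $p/q$ to the line of $I$ lies in $I'$.
\end{thm}

If the slope of $I$ is a Diophantine number, this simply says $\dist(p/q,I)\ge e^{-C'q}$. The theorem can be seen as a quantitative counterpart of the result of Le Calvez and Tal quoted in the introduction. The combination of free discs, Kac's formula and a bound on the modulus of continuity has been used for pseudo-rotations in \cite{AFLXZ20,WZ18}.

\begin{proof}
In this proof, constants depend only on $F$ and $I'$. We may assume that $\dist(p/q,I)\le1$. We may also assume that $q$ is large, since this excludes only finitely many points, each at a positive distance from $I$.

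Put $G=F^q-p$, $g=f^q$ and $\delta=q\dist(p/q,I)>0$. Use orthonormal coordinates whose second component is $\ell$. After changing the sign of $\ell$ if necessary,
\[
 \rho(G)=[-a_-,a_+]\times\{\delta\},\qquad a_\pm\ge cq,\qquad|G-\id|\le C_1q,
\]
with constants $c>0$ and $C_1\ge1$. As $I$ has no rational points, $g$ has no periodic points. Let $\mu_\pm$ be $g$-ergodic measures with rotation vectors $\rho_\pm=(\pm a_\pm,\delta)$.

Let $B$ be an open round disc of diameter less than $1$ with $G(B)\cap B=\emptyset$. We identify $B$ with its projection to $\T^2$. A \emph{return} is a triple $(z,n,v)$ with $z\in B$, $n\ge1$, $v\in\Z^2$ and $G^n(z)\in B+v$. Every return has $|v|\le2C_1qn$.

\medskip\noindent\textbf{Step 1:} \emph{Every return satisfies $v\ne0$ and $\ell(v)\ge-C_2\delta n$, where $C_2=4C_1/c$.}

Consider finitely many returns $(z_i,n_i,v_i)$ on distinct $g$-orbits. The points $g^k(z_i)$ with $0\le k\le n_i$ are all distinct. So there is a homeomorphism supported in $B$ which sends each $g^{n_i}(z_i)$ to $z_i$ and fixes the points $g^k(z_i)$ with $0<k<n_i$. Let $\phi$ be its lift supported in $B+\Z^2$, and put $G'=\phi\circ G$. Then $(G')^{n_i}(z_i)=z_i+v_i$, so that $v_i/n_i\in\rho(G')$.

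The map $G'$ has no fixed point. Indeed, a fixed point outside $B+\Z^2$ would be fixed by $G$, and one inside would contradict $G(B)\cap B=\emptyset$. By Brouwer's theorem, an orientation-preserving homeomorphism of the plane without fixed points has no periodic points. Applied to a single return, this shows $v\ne0$.

Suppose now that a return has $\ell(v)<-C_2\delta n$. The ray from $v/n$ through $0$ meets the line $\{\ell=\delta\}$ at a point whose first coordinate has modulus at most $2C_1q/C_2=cq/2$. So $0$ lies in the interior of the triangle with vertices $v/n$, $\rho_-$ and $\rho_+$. We choose $G'$ so that $\rho(G')$ almost contains this triangle.

If $\mu_+(B)=0$, then $\mu_+$ is invariant for every $G'$ as above, with the same rotation vector. If $\mu_+(B)>0$, then a $\mu_+$-typical point of $B$ has returns $(z_+,n_+,v_+)$ with $v_+/n_+$ arbitrarily close to $\rho_+$, and we add such a return to our list. We treat $\mu_-$ in the same way.

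The two typical points lie on different orbits. The point $z$ can be chosen off both of them, since being a return with given $n$ and $v$ is an open condition. For the resulting map $G'$, the origin is an interior point of the convex set $\rho(G')$. This contradicts Theorem~\ref{thm:franks}.

\medskip\noindent\textbf{Step 2: A large free disc.} We have $|\int(G-\id)\,d\mu_+|\ge cq$ and $|G-\id|\le C_1q$. So the set $Y=\{|G-\id|\ge cq/2\}\subseteq\T^2$ has measure at least $c/(2C_1)$.

Let $L\ge1$ be a Lipschitz constant of $F$, and put $\varepsilon=L^{-q}/10$. For large $q$, every disc $B$ of radius $\varepsilon$ centred in $Y$ satisfies $G(B)\cap B=\emptyset$. The set $Y$ is covered by $O(\varepsilon^{-2})$ such discs. So we can choose $B$ with
\[
 m:=\mu_+(B)\ge e^{-C_3q}.
\]

For $\mu_+$-almost every $z\in B$, let $(z,n(z),v(z))$ be the first return. The first return map preserves the restriction of $\mu_+$ to $B$. Hence Kac's formula gives
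\[
 \int_Bn\,d\mu_+=1,\qquad\int_B\ell(v)\,d\mu_+=\int_B\ell\big(G^{n(z)}(z)-z\big)\,d\mu_+=\delta .
\]
By Step~1, $\int_B|\ell(v)|\,d\mu_+\le(1+2C_2)\delta$.

On a subset of $B$ of measure at least $m/2$ we have $n\le2/m$, and thus $0<|v|\le4C_1q/m$. Consequently
\[
 (1+2C_2)\,\delta\ \ge\ \frac m2\,\Psi_I(4C_1q/m).
\]
Dividing by $q$ and using $m\ge e^{-C_3q}$ gives the result.
\end{proof}

\begin{cor}\label{cor:generic}
The segments which are rotation sets of Lipschitz homeomorphisms form a meagre subset of the space of all segments. The same is true within the space of segments of any fixed irrational slope.
\end{cor}

\begin{proof}
Let $\mathcal U_n$ be the set of segments $I$ for which there are $p\in\Z^2$ and $q\ge n$ such that $p/q$ projects into the open middle third of $I$ and
\[
 \dist(p/q,I)<e^{-q^2}\,\Psi_I(e^{q^2}).
\]
For fixed $R$, the number $\Psi_I(R)$ depends continuously on $I$, so $\mathcal U_n$ is open. It contains all segments of irrational slope with a rational midpoint, since $p/q$ need not be reduced. So it is dense in both spaces.

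The segments containing a rational point form a meagre set in both spaces. By Theorem~\ref{thm:liou}, no other segment of $\bigcap_n\mathcal U_n$ is the rotation set of a Lipschitz homeomorphism.
\end{proof}

Theorems~\ref{thm:dio} and~\ref{thm:liou} together give the following picture for segments of irrational slope without rational points.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
 & on a Diophantine line & in $\bigcap_n\mathcal U_n$\\
\hline
size of the class & full measure & residual\\
\hline
rotation set of a $C^\infty$ diffeomorphism & always & never\\
\hline
rotation set of a Lipschitz homeomorphism & always & never\\
\hline
\end{tabular}
\end{center}

The smooth realisation problem is thus decided for typical segments, in the sense of measure and in the sense of category, with opposite answers. The following points remain undecided.

\begin{questions}\mbox{}
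\begin{itemize}
\item[(a)] Theorem~\ref{thm:dio} allows rational approximation at a polynomial rate, and Theorem~\ref{thm:liou} forbids it at a superexponential rate. Where is the threshold, and is it the same for Lipschitz and for $C^\infty$ maps?
\item[(b)] Can a segment on a Diophantine line be the rotation set of a real-analytic diffeomorphism?
\item[(c)] Can it be the rotation set of a smooth area-preserving diffeomorphism?
\end{itemize}
\end{questions}

\end{document}
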